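\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{algorithm,algorithmic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\E}{E}

\begin{document}
\title{Asymptotically Tight Tours for the Regular Graphic TSP\\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds, in any connected $k$-regular graph on $n$ vertices, a tour of length at most $\left(1+\frac{2+o(1)}{k}\right)n$, in time $(nk)^{1+o(1)}$. The constant $2$ is best possible. The best previous polynomial time bound was $\left(1+O\left(\frac{\log k}{k}\right)\right)n$. Tours of length $\left(1+O\left(\frac1k\right)\right)n$ were known to exist, but without the sharp constant and without an efficient algorithm. Our algorithm also partitions the vertices into $(1+o(1))n/k$ paths, which proves the Magnant--Martin conjecture asymptotically.

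We also show that the $O(nk\log k)$ time algorithm of Chiplunkar and Vishwanathan, without any change, returns a tour of length $\left(1+O\left(\frac{\log^2k}{k}\right)\right)n$.
\end{abstract}

\section{Introduction}

The traveling salesperson problem ({\sc TSP}) asks for a cheapest cycle through all the vertices of an edge-weighted complete graph. When the weights form a metric, the algorithm of Christofides \cite{Chr} achieves the ratio $3/2$, which stood until the work of Karlin, Klein and Oveis Gharan \cite{KKO}. In the {\sc GraphTSP} the metric is that of a connected unweighted graph, so a tour is a closed walk that visits every vertex. Here Seb\H{o} and Vygen \cite{SV} obtained the ratio $7/5$, and Gupta, Sohrabi and Tun\c{c}el \cite{GST} recently obtained $89/64$.

Vishnoi \cite{Vis} discovered that the problem becomes much easier on simple $k$-regular graphs as $k$ grows. By sampling a random cycle cover, he found tours of length $(1+O(1/\sqrt{\log k}))n$ in polynomial time. Chiplunkar and Vishwanathan \cite{CV} replaced his sampler by a random edge coloring, and obtained length $\left(1+\frac{7}{\ln k-O(1)}\right)n$ in time $O(nk\log k)$; their conference version lowers the $7$ to any constant above $4+\ln4$. Feige, Ravi and Singh \cite{FRS} reached $(1+O(1/\sqrt k))n$ using linear forests, and observed that $(1+\Omega(1/k))n$ can be necessary.

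The best earlier bounds are in two papers by Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser. The first \cite{C1} finds a tour of length $(1+O(\log k/k))n$ in randomized polynomial time. The second \cite{C2} shows that the vertices can be partitioned into at most $2n/(k+1)$ paths, and hence that a tour of length $(1+O(1/k))n$ exists. That proof does not give an efficient algorithm. In this paper we determine the constant in front of $1/k$, and attain it in almost linear time.

\begin{theorem}\label{thm_main}
There are an absolute constant $\varepsilon>0$ and a randomized algorithm with the following property. On a connected $k$-regular graph with $n$ vertices it takes time $(nk)^{1+o(1)}$, and with probability at least $1-1/n$ it returns a tour of length at most
\[\left(1+\frac2k+O\left(\frac1{k^{1+\varepsilon}}\right)\right)n.\]
\end{theorem}

To see that the constant $2$ cannot be lowered, let $j\in\{1,2\}$ have the parity of $k$. From $K_{k+2}$ remove the edges of a star with $j+1$ leaves, and a perfect matching on the other vertices. Take $k$ copies of this graph, and join $j$ new vertices to all the star centers. The result is connected and $k$-regular, with $n=k(k+2)+j$. A tour makes at least $k+2$ steps inside each copy, and two more to enter and leave it. Its length is therefore at least $k(k+4)=(1+2/k-O(1/k^2))n$.

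Magnant and Martin \cite{MM} conjectured that the vertices of a $k$-regular graph can be partitioned into at most $n/(k+1)$ paths, which would be tight for disjoint cliques. This is known for dense graphs \cite{GL}, and when $o(n)$ vertices may be left uncovered \cite{MMPS}. Our proof removes the factor $2$ in the general bound of \cite{C2}.

\begin{corollary}\label{cor_paths}
The vertices of every $k$-regular graph on $n$ vertices can be partitioned into at most $(1+O(k^{-\varepsilon}))n/k$ paths.
\end{corollary}

A uniformly random cycle cover cannot give these bounds, since on disjoint cliques it has about $(n/k)\ln k$ cycles. We instead begin by reserving a few short random walks. We then order the remaining vertices in a balanced random way, and extend the walks to a cycle cover in which almost every arc respects the order. This forces almost every cycle to contain a reserved walk. Finally, we merge cycles by rewiring the reserved walks, whose distribution we know exactly.

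Several ingredients have earlier sources. Joining random layers by matchings is a standard way to build paths; see \cite{LMS,MMPS}. Our order comes from repeated halving along pairs, as in \cite{CV} and in discrepancy theory \cite{MWW}. We analyze it with the container method of Kleitman and Winston \cite{KW} and Sapozhenko \cite{Sap}. Our two merging moves are Karp's patching \cite{Karp} and sequences of rotations like those in \cite{C2}, and we finish with a parity correction as in \cite{Chr,FRS}.

Section \ref{sec_alg} describes the algorithm, and Sections \ref{sec_cover} and \ref{sec_merge} analyze its two phases. Only one step, a minimum cost flow computation, keeps a run of the algorithm from taking $O(nk\log k)$ time. Section \ref{sec_fast} gives a slightly weaker bound within that time.

\section{The Randomized Algorithm}\label{sec_alg}

Let $G=(V,E)$ be the input graph, and let $\Gamma(v)$ be the set of neighbors of $v$. We assume that $k$ exceeds a large constant, since otherwise a doubled spanning tree suffices. The notation $\tO$ hides powers of $\log k$. An event is \textit{likely} if its probability tends to $1$ as $k\to\infty$, uniformly in $G$. Put
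\[\Phi=\frac nk,\quad q=\lfloor k^{1/20000}\rfloor,\quad N=\lceil q^{15}\Phi\rceil,\quad D=\frac N\Phi,\quad R=q^{16},\quad L=4R^2,\quad t=2R^{132}.\]
Thus $q^{15}\le D\le2q^{15}$ and $t^9\le k$. Choose $m$ so that $m-1$ is a power of two between $k/(4q^4)$ and $k/(2q^4)$. We make no attempt to optimize the exponents.

\begin{definition}
The bipartite graph $H$ has two \textit{nodes} for each vertex of $G$, a \textit{row} and a \textit{column}. Row $v$ is joined to column $u$ whenever $u\in\Gamma(v)$. This edge represents the arc $(v,u)$, with tail $v$ and head $u$.
\end{definition}

The first phase, {\sc RandCover}, constructs a permutation $\pi$ of $V$, which we view as a collection of directed cycles. A few of its arcs may join nonadjacent vertices.

\begin{algorithm}[ht]
\caption{{\sc RandCover}$(G)$}
\begin{algorithmic}[1]
\STATE Sample $N$ independent random walks of $t$ steps with uniform starting vertices. Call them \textit{strands}. A vertex $v$ is \textit{crowded} if the strands visit $\Gamma(v)$ more than $4Dt$ times.
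\STATE Delete the inner vertices of all strands, and then repeatedly peel off vertices of degree less than $k/3$. Let $V_0$ be the remaining set.
\STATE \textit{Keep} a strand if it is a path, meets no other strand, has both ends in $V_0$, and has no crowded neighbor. Let $V_1$ be $V_0$ without the ends of the kept strands.
\STATE Let $B_0$ be the subgraph of $H$ induced by the nodes of $V_0$. Obtain $B$ from $B_0$ by deleting, for each kept strand, the row of its first vertex and the column of its last vertex.
\STATE Compute $\ell:V_1\to\{1,\ldots,m-1\}$ by {\sc RandLabels}. Both nodes of $v\in V_1$ get the label $\ell(v)$. The other nodes of $B$ are \textit{terminals}. Terminal rows get label $0$, and terminal columns label $m$.
\STATE For a row $v$ and a column $u$ of $B$, call $vu$ \textit{free} if it is an edge of $B$ and $\ell(v)<\ell(u)$. Let $\cost(v,u)$ be $0$ for free pairs, and $\max(1,\dist_G(v,u))$ for all other pairs.
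\STATE Find a bijection from the rows of $B$ to its columns of minimum total cost $K$.
\STATE \textbf{Return} the permutation $\pi$ formed by this bijection and the arcs of the kept strands, with all remaining vertices as fixed points.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{{\sc RandLabels}}
\begin{algorithmic}[1]
\STATE Set $I(v):=\{1,\ldots,m-1\}$ for every $v\in V_1$.
\FOR{$\log_2(m-1)$ rounds}
\STATE Declare every vertex of $V_1$ to be waiting.
\WHILE{more than $\Phi$ vertices are waiting}
\STATE Choose uniformly a waiting vertex $v$, then a vertex $y\in\Gamma(v)\cap V_0$, and then a waiting vertex $v'\in\Gamma(y)$ with $I(v')=I(v)$.
\STATE Replace $I(v)$ by its lower or upper half, using a fair coin. If $v'\ne v$, replace $I(v')$ by the other half. These vertices stop waiting.
\ENDWHILE
\STATE Halve the interval of each vertex still waiting, using independent fair coins.
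\ENDFOR
\STATE \textbf{Return} $\ell$, where $I(v)=\{\ell(v)\}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm_cover}
It is likely that $K=\tO(\Phi/q)$, and that only $\tO(\Phi/q)$ cycles of $\pi$ contain no kept strand.
\end{theorem}

Steps 1--5 take $O(nk\log k)$ time. Step 7 is a minimum cost flow problem with $O(nk)$ arcs. Its network consists of the free edges, a bidirected copy of $G$ with unit costs, unit cost arcs from each row $v$ to the copies of $v$ and its neighbors, and a zero cost arc from the copy of $u$ to each column $u$. Minimum cost flow with polynomially bounded integer data can be solved exactly in almost linear time \cite{CKL,BCK}. Decomposing the flow gives $\pi$, together with a walk in $G$ for each of its arcs, in further time $O(nk+K)$. We abandon the run if $K>n$.

The second phase modifies $\pi$ only at the arcs of kept strands, which we call \textit{kept arcs}.

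\begin{definition}
An arc $e'$ is a \textit{successor} of an arc $e$, and $e$ is a \textit{predecessor} of $e'$, if the head of $e'$ is adjacent to the tail of $e$. Two arcs are \textit{partners} if each is a successor of the other. A kept arc is \textit{intact} until it is removed from $\pi$.

The tails of the kept arcs are \textit{marks}. A cycle of $\pi$ is \textit{light} if it has at least one and fewer than $(1-4/q)Dt$ marks. Two intact arcs are \textit{close} if their tails are on the same cycle and are fewer than $Dt$ places apart in the cyclic order of its marks. In particular, an arc is close to itself.
\end{definition}

\begin{algorithm}[ht]
\caption{{\sc MergeCycles}$(\pi)$}
\begin{algorithmic}[1]
\STATE While two intact partners lie on different cycles, exchange their heads. This merges the two cycles.
\STATE Call the light cycles that remain \textit{fresh}. A cycle stops being fresh when it is modified.
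\STATE From each vertex $v$ of a kept strand, run $q^2$ independent random walks of three steps. Call $v$ \textit{open} if none of them ends in $\Gamma(v)$.
\FOR{$qN$ trials}
\STATE Choose a uniform kept arc $e_1$, and for $i<L$ a uniform kept successor $e_{i+1}$ of $e_i$. Skip the trial if there is none. Write $e_i=(v_i,u_i)$.
\IF{the $e_i$ are intact and have open ends, no two of them are close, and at least $R$ of them lie on fresh cycles}
\STATE Replace them by $(v_1,u_2),\ldots,(v_{L-1},u_L)$ and $(v_L,u_1)$. Call the last pair a \textit{gap}.
\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

All new arcs other than gaps are arcs of $G$. The successor and partner lists can be built in $O(Ntk)$ time, step 1 needs one pass through the partners, and a trial takes $O(LDt)$ time if we maintain the cyclic lists of marks. The total is $O(nk)$. Each successful trial destroys at least $R$ fresh cycles, so there are at most $N/R=O(\Phi/q)$ gaps.

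\begin{theorem}\label{thm_merge}
It is likely that only $O(\Phi/q)$ light cycles remain after {\sc MergeCycles}.
\end{theorem}

We now deduce the results of the introduction. There are at most $Nt=\Phi Dt$ marks. So by Theorems \ref{thm_cover} and \ref{thm_merge}, the final permutation likely has at most $\Phi/(1-4/q)+\tO(\Phi/q)=\Phi+\tO(\Phi/q)$ cycles. Deleting the gaps, the arcs of positive cost, and one arc from each cycle leaves $\Phi+\tO(\Phi/q)$ paths of $G$. Applied to each component of a regular graph, this proves Corollary \ref{cor_paths}.

For Theorem \ref{thm_main}, replace each arc that is not a gap by its walk in $G$. This uses at most $n+K$ edges, and only the ends of gaps can have odd degree. Let $P$ be the transition matrix of the random walk on $G$, and let
\[\kappa(v)=kP^4(v,v)\]
be the probability that three steps from $v$ end in $\Gamma(v)$. By the Cauchy--Schwarz inequality, the ball of radius $2$ around $v$ has at least $k/\kappa(v)$ vertices. Choose a maximal set of open vertices at pairwise distance at least $5$, and call them centers. At most $\Phi/q$ centers have $\kappa\le1/q$, and the expected number of open vertices with $\kappa>1/q$ is at most $ne^{-q}$. So there are likely $O(\Phi/q)$ centers.

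Assign each open vertex to a center within distance $4$. Join two centers if some vertices assigned to them are adjacent, and take a spanning forest. Each forest edge stands for a walk of length at most $9$. The ends of a gap are connected through open vertices, so their centers lie in the same tree. Add, modulo $2$, the walks from the ends of each gap to their centers and the forest path between these centers. This corrects all parities with at most $8$ edges per gap and $9$ per center. The resulting even multigraph has at most $\Phi+\tO(\Phi/q)$ components, which we connect by doubled edges of $G$. An Euler tour then has length at most $n+2\Phi+\tO(\Phi/q)$. These steps take $O(nk)$ time, since in choosing the centers each distance label, truncated at $5$, decreases at most five times. The best of $O(\log n)$ independent runs satisfies Theorem \ref{thm_main}, for any fixed $\varepsilon<1/20000$.

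\section{Analysis of {\sc RandCover}}\label{sec_cover}

We bound $K$ through the dual of the assignment problem. The dual solution depends on the labels, so we approximate it by a function with a short description and take a union bound. A first approximation gives $K=O(q\Phi)$, and shows that the labels matter only on a small set of nodes. A second approximation on that set has a much shorter description, and gives the theorem.

For a function $g$ on nodes and an edge $e=vu$ with row $v$ and column $u$, put $\nabla g(e)=g(u)-g(v)$. For an edge set $F$, put
\[\nabla_Fg=\frac1k\sum_{e\in F}\nabla g(e),\qquad\|g\|_F=\frac1k\sum_{e\in F}|\nabla g(e)|.\]
Let $\Sigma(g)$ be the sum of $g$ over the columns of $B$ minus its sum over the rows of $B$. With $b(w)=1-\deg_B(w)/k$, we have
\begin{equation}\label{eq_sigma}
\Sigma(g)=\nabla_Bg+\Sigma(bg).
\end{equation}

We use Freedman's inequality \cite{Fre} in the following form. For a martingale with increments $O(1)$, and any $v,s>0$, the probability that its conditional variances sum to at most $v$ while it deviates by more than $O(\sqrt{vs}+s)$ is at most $2e^{-s}$. In particular, for $0<\alpha\le1$, a sum of independent variables in $[0,O(1)]$ with mean $y$ is within $\alpha y+O(s/\alpha)$ of $y$, except with probability $2e^{-s}$. We refer to the latter as the Chernoff bound.

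We first show that removing the strands does little harm. Call a vertex $v$ \textit{balanced} if the number of strands whose second vertex is in $\Gamma(v)$ is between $D/2$ and $2D$, and the same holds for next-to-last vertices. Call $v$ and its nodes \textit{normal} if $|\Gamma(v)\setminus V_1|\le4Dt$. Normal nodes have $b\le4Dt/k$.

\begin{lemma}\label{lem_strands}
The following are likely.
\begin{enumerate}
\item[(a)] All but $n/k^3$ vertices are balanced and normal.
\item[(b)] At most $\Phi/(t\sqrt k)$ strands are not kept, and $O(\Phi/\sqrt k)$ vertices lie neither in $V_0$ nor on a kept strand.
\item[(c)] Every function $f$ on $B_0$ that is within $10$ of a $1$-Lipschitz function on $V$ satisfies $|\Sigma(bf)|\le(\|f\|_{B_0}+\Phi)/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Chernoff bound, a given vertex is crowded or unbalanced with probability $e^{-\Omega(D)}$. A peeled vertex that is not crowded has at least $k/2$ neighbors peeled before it, and every peeled vertex has fewer than $k/3$ neighbors peeled after it. So there are at most three times as many peeled vertices as crowded ones. A vertex is normal unless it is crowded or has a peeled neighbor, and (a) follows from Markov's inequality.

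The expected number of strands that meet themselves or another strand is at most $N(t+1)^2(1/k+N/n)=O(D^2t^2\Phi/k)$. The other strands that are not kept are disjoint, and each contains a peeled vertex or a neighbor of a crowded vertex. This gives (b).

For (c), let $W$ be the transition matrix of $H$, and let $a_e=\mathbf 1_v-\mathbf 1_u$ for an edge $e=vu$ of $H$. Put $\Lambda=I-W=\frac1k\sum_ea_ea_e^T$ and $|x|_*^2=x^TW\Lambda^+Wx$, where $\Lambda^+$ is the pseudoinverse. For a uniform edge $e$,
\[\E|a_e|_*^2\le\frac{\operatorname{tr}W^2}{n}=\frac2k,\qquad|\E a_e|_*^2=\frac1n,\]
the latter because $\E a_e$ has entries $\pm1/n$ and is an eigenvector of $W$ with eigenvalue $-1$. The $i$th arcs of the strands are independent and uniform. Hence the sum $a$ of $a_e$ over all strand arcs has $\E|a|_*^2\le t^2(2N/k+N^2/n)=O(t^2D^2\Phi/k)$, and it is likely that $|a|_*^2\le t^3\Phi/k$.

Extend $f$ to $H$ by the Lipschitz function. Then $\nabla f=O(1)$ everywhere, and $f^T\Lambda f=O(\|f\|_{B_0}+Nt)$. Since $Wa$ is orthogonal to the kernel of $\Lambda$,
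\[|a^TWf|\le|a|_*\sqrt{f^T\Lambda f}=O\big((\|f\|_{B_0}+\Phi)/t^2\big).\]
Let $F$ be the set of edges of $H$ with neither end in $B$. By the definition of $b$,
\[\Sigma(bf)=\sum_{\text{rows }v\notin B}Wf(v)-\sum_{\text{columns }u\notin B}Wf(u)-\nabla_Ff.\]
The nodes outside $B$ are the two nodes of each kept arc and the two nodes of each vertex counted in (b). So the first two terms equal $a^TWf+O(\Phi/\sqrt k)$. By (a), the last is $O(NDt^2/k+n/k^3)$. This proves (c).
\end{proof}

Next we show that the labels are well balanced. Fix the strands. Below, means and variances of functions on $\{1,\ldots,m-1\}$ refer to the uniform distribution, a bar denotes the mean, and the oscillation of a function is its maximum minus its minimum.

\begin{lemma}\label{lem_labels}
Let $\phi_v$ for $v\in V_1$, and $\chi_y$ for $y\in V_0$, be functions on $\{1,\ldots,m-1\}$ of oscillation at most $2$, with every $\chi_y$ monotone. Put
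\[\mathcal V=\frac1k\sum_{v\in V_1}\ \sum_{y\in\Gamma(v)\cap V_0}\Var(\phi_v-\chi_y).\]
For $s\ge\ln k$, with probability at least $1-e^{-2s}$,
\[\Big|\sum_{v\in V_1}\big(\phi_v(\ell(v))-\bar\phi_v\big)\Big|=\tO\Big(\sqrt{s(\mathcal V+\Phi+s)}\Big).\]
\end{lemma}

\begin{proof}
We may assume that all the functions have mean zero. Let $g_v=\frac1k\sum_y(\phi_v-\chi_y)^2$, where $y$ ranges over $\Gamma(v)\cap V_0$. During {\sc RandLabels}, let $X$ be the sum over $v$ of the average of $\phi_v$ on $I(v)$, and define $Y$ in the same way from $g_v$. Then $X$ is a martingale with bounded increments, which starts at $0$ and ends at the sum to be bounded. Also, $Y$ starts at $\mathcal V$.

The pairs formed in a round do not depend on the coins of that round. Given the pairs, the new value of $Y$ is a sum of independent bounded nonnegative variables, whose mean is the old value. Apply the Chernoff bound with $\alpha=1/\log k$ in each round. Except with probability $e^{-3s}$, we get $Y=O(\mathcal V+s\log^2k)$ at the start of every round.

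Let $\Delta_I\phi$ be half the difference between the averages of $\phi$ on the two halves of $I$. Its square is at most the average of $\phi^2$ on $I$. If a step chooses $v,y,v'$ with interval $I$, then the squared increment of $X$ is at most
\[2\big(\Delta_I(\phi_v-\chi_y)\big)^2+2\big(\Delta_I(\phi_{v'}-\chi_y)\big)^2+2(\Delta_I\chi_y)^2\,\mathbf 1[v=v'].\]
Suppose that $r$ vertices are waiting, of which $r_{y,I}$ are neighbors of $y$ with interval $I$. Each such triple has probability at most $3/(rk\,r_{y,I})$. By monotonicity, $\sum_I(\Delta_I\chi_y)^2=O(1)$ for every $y$. Summing over the triples, the conditional variance of the step is $O((Y+\Phi)/r)$, with $Y$ taken at the start of the round.

Since $\Phi<r\le n$, these variances sum to $O((Y+\Phi)\log k)$ over a round. The vertices left waiting add $O(\Phi)$. The total over all rounds is $\tO(\mathcal V+\Phi+s)$, and Freedman's inequality completes the proof.
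\end{proof}

We say that an object has \textit{complexity} $s$ if a fixed decoding rule recovers it from $G$, the strands, and $s$ bits. We use a bounded number of decoding rules. Since $\sum_{s\ge\ln k}2^se^{-2s}=o(1)$, it is likely that Lemma \ref{lem_labels} holds simultaneously for all $s\ge\ln k$ and all families $(\phi_v)$ of complexity $s$. Each $\phi_v$ needs to be described only up to an additive constant. The functions $\chi_y$ need no description, since we may fix a best choice for each family. We always apply the lemma to rows and columns separately.

We now turn to the dual. By assignment duality there is an integer function $z$ on the nodes of $B$ with $K=\Sigma(z)$ and $z(u)-z(v)\le\cost(v,u)$ for all rows $v$ and columns $u$, with equality on the chosen pairs. Let
\[h(x)=\min_{\text{rows }v}\big(z(v)+\dist(v,x)\big),\]
an integer $1$-Lipschitz function on $V$. As $|\cost-\dist|\le1$, we have $|z-h|\le1$ on columns. The equalities then give $|z-h|\le2$ on rows. Define
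\[\hat z(v)=z(v)+\frac{\ell(v)}m\ \text{ on rows},\qquad\hat z(u)=z(u)-1+\frac{\ell(u)}m\ \text{ on columns}.\]
On the nodes of $B_0$ outside $B$, put $\hat z=h+5$ for rows and $\hat z=h-5$ for columns. A free edge has $\nabla z\le0$, and any other edge of $B$ has $\nabla z\le1$ and $\nabla\ell\le0$. Therefore $\nabla\hat z\le0$ on all of $B_0$, and $|\hat z-h|\le5$.

\begin{definition}
An \textit{envelope} is a function $f$ from a set of nodes of $B_0$ to $\frac1m\mathbb Z$, within $10$ of $h$, such that $f\le\hat z$ on rows and $f\ge\hat z$ on columns. Its rounding at the label $a$ is
\[f_w(a)=\lceil f(w)-a/m\rceil\ \text{ for a row }w,\qquad f_w(a)=\lfloor f(w)-a/m\rfloor+1\ \text{ for a column }w.\]
For a node $w$ of $B$ we write $f^\ell(w)=f_w(\ell(w))$.
\end{definition}

Let $\omega(w)$ be $\lceil f(w)\rceil-f(w)$ on rows and $f(w)-\lfloor f(w)\rfloor$ on columns. The following facts come directly from the definition.
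\begin{enumerate}
\item[(R1)] $f^\ell\le z$ on rows and $f^\ell\ge z$ on columns.
\item[(R2)] Each $f_w$ is monotone, with values in $\{\lfloor f(w)\rfloor,\lceil f(w)\rceil\}$. Its mean is $f(w)-\omega(w)/(m-1)$ for a row and $f(w)+\omega(w)/(m-1)$ for a column.
\item[(R3)] $f^\ell=f+\omega$ on terminal rows and $f^\ell=f-\omega$ on terminal columns.
\end{enumerate}

The next lemma is a version of the Kleitman--Winston procedure. Given an edge set $F$, the \textit{excess} of a node is the sum of $\max(\nabla f(e),0)$ over the edges $e\in F$ at that node.

\begin{lemma}\label{lem_container}
Let $F$ be a set of edges of $B_0$, and let $Q$ be a vertex cover of $F$ such that every $F$-neighbor of a node of $Q$ has $F$-degree at least $d\ge1$. Let every node of $F$ be within distance $2$ in $G$ of a set $T\subseteq V$, and let $\gamma\ge1$. Then there is an envelope $f$ on the nodes of $F$, with excess at most $\gamma$ on $Q$, which is determined by these data, the restriction of $h$ to $T$, and
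\[\tO\left(1+\frac{|Q|}d+\frac{k\|f\|_F}{d\gamma}\right)\]
bits. To recover $f$ only up to an additive integer on each component of $F$, the restriction of $h$ can be replaced by $O(|T|)$ bits.
\end{lemma}

\begin{proof}
Let $c(w)\in T$ be a point nearest to $w$. Start with $f(w)=h(c(w))-7$ on rows and $f(w)=h(c(w))+7$ on columns. While some node of $Q$ has excess above $\gamma$, take the node $w\in Q$ of largest excess, breaking ties by a fixed order, and ask whether $f(w)=\hat z(w)$. If not, move $f(w)$ by $1/m$ towards $\hat z(w)$. If so, set $f(w'):=f(w)$ for every edge $ww'\in F$ on which $\nabla f>0$. Since $\nabla\hat z\le0$, the function $f$ remains an envelope. Row values only rise and column values only fall, so there are $O(mk|Q|)$ questions.

The quantity $\Psi=k\nabla_Ff$ starts at $O(k|Q|)$ and never increases. The excess of $w$ is at least $\max(\gamma,\Psi/|Q|)$, and a positive answer reduces $\Psi$ by at least $d$ times this excess. So $\Psi\le|Q|$ after $O((1+|Q|/d)\log k)$ positive answers. At most $(|Q|+k\|f\|_F)/(d\gamma)$ more can follow, where $f$ is the final function. Let $j\ge|Q|/k$ be the resulting bound on the number of positive answers. Their positions can be listed in $O(j\log k)$ bits, and determine the whole process.

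Finally, join points of $T$ at distance at most $5$. The values of $h$ on a component of this graph are determined, up to a common integer, by $O(1)$ bits per point. Each component of $F$ uses only one such component, and the process commutes with integer shifts.
\end{proof}

Let $T_0$ be a maximal set of vertices at pairwise distance at least $3$, so that $|T_0|\le\Phi$. From now on, $f$ is the envelope given by Lemma \ref{lem_container} for all of $B_0$, with $Q$ the set of all nodes, $d=k/3$, $T=T_0$ and $\gamma=q$. Let $U$ be the set of nodes where $f$ is not an integer, and put
\[\mu=\|f\|_{B_0},\qquad\sigma=\sum_{w\in B}|z(w)-f^\ell(w)|,\qquad\Omega=\sum_{w\in B_0}\omega(w),\qquad\Omega_1=\sum_{w\text{ terminal}}\omega(w).\]
Up to integer shifts, $f$ has complexity $s=\tO(\Phi+\mu/q)$. We take $s\ge\Phi\ln k$.

\begin{lemma}\label{lem_crude}
It is likely that $\mu,\sigma,\Omega_1=O(q\Phi)$, that $s=\tO(\Phi)$, and that $|U|=O(n/q^{14})$.
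\end{lemma}

\begin{proof}
Each node has at most $qm\le k/6$ edges with $\nabla f>0$. Every other edge $vu$ at a node of $U$ satisfies
$\omega(v)+\omega(u)+|\nabla f(vu)|=\lceil f(v)\rceil-\lfloor f(u)\rfloor\ge1$. Degrees in $B_0$ are at least $k/3$, so
\begin{equation}\label{eq_U}
|U|=O(\Omega+\mu).
\end{equation}

Condition on the inner vertices of the strands. They determine $B_0$, the balanced vertices, and the decoding rule for $f$. The first vertices of the strands are now independent uniform neighbors of the second vertices. Let $g:V\to[0,O(1)]$ be supported on balanced vertices. The sum of $g$ over the first vertices has mean between $\frac D{2k}\sum g$ and $\frac{2D}k\sum g$, and the same holds for the last vertices. Apply the Chernoff bound, with a union bound over the descriptions of $f$, to the functions $\omega(w)$ and $\frac1k\sum_{e\ni w}|\nabla f(e)|$ on rows and on columns, restricted to the balanced vertices of $V_0$. By Lemma \ref{lem_strands}, unbalanced vertices and strands that are not kept account for only $O(\Phi)$. So it is likely that
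\begin{equation}\label{eq_ends}
\Omega_1\ge\frac{D\Omega}{4k}-O(s),\qquad\|f\|_{B_0\setminus B}=O\left(\frac{D\mu}k+s\right).
\end{equation}
The excess bound gives $\nabla_{B_0}f\le2q\Phi-\mu$. Together with (\ref{eq_sigma}), (\ref{eq_ends}) and Lemma \ref{lem_strands}(c), this yields $\Sigma(f)\le-\mu/2+O(q\Phi+s)$.

For an edge $vu$, the variance of $f_v-f_u$ is $O(|\nabla f(vu)|+1/m)$, and it is zero if neither end is in $U$. Hence
\begin{equation}\label{eq_var}
\frac1k\sum_{vu\in B_0}\Var(f_v-f_u)=O(\mu+|U|/m)=O(\mu+\Omega/m).
\end{equation}
Apply Lemma \ref{lem_labels} with the roundings on one side as $\phi$ and those on the other side as $\chi$. By (R1)--(R3),
\[K+\sigma=\Sigma(f^\ell)\le\Sigma(f)-\Omega_1+\frac\Omega{m-1}+\tO\Big(\sqrt{s(\mu+\Omega/m+s)}\Big).\]
By (\ref{eq_ends}) we have $\Omega/m=O(q^{-11}(\Omega_1+s))$. Therefore
\[K+\sigma+\frac{\mu+\Omega_1}2\le O(q\Phi)+\tO\Big(\sqrt{s(\mu+\Omega_1+s)}\Big).\]
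Since $K\ge0$ and $s=\tO(\Phi+\mu/q)$, this forces $\mu,\sigma,\Omega_1=O(q\Phi)$ and $s=\tO(\Phi)$. Then $\Omega=O(qn/D)$ by (\ref{eq_ends}), and (\ref{eq_U}) bounds $|U|$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_cover}}]
In this proof, neighbors and degrees refer to $B$. Put $\theta=q^{-3}$. Start with $T=Z_0=\emptyset$. While some node has at least $\theta k$ neighbors in $U\setminus Z_0$, add it to $T$ and add all its neighbors to $Z_0$. Let $Z$ consist of $Z_0$ and the nodes with at least $\theta k$ neighbors in $Z_0$. Then $Z$ is determined by $T$ and lies within distance $2$ of it, and
\[|T|\le\frac{|U|}{\theta k}=O(\Phi/q^{11}),\qquad|Z|\le\frac{2k|T|}\theta=O(n/q^8).\]
Every node has at most $\theta k$ neighbors in $U\setminus Z$, and a node outside $Z$ has at most $2\theta k$ neighbors in $U$. Partition the edges of $B$ as follows.
\begin{itemize}
\item $F_1$ consists of the edges of $B[Z]$ whose row has degree at least $\theta k$ in $B[Z]$.
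\item $F_2$ consists of the edges of $B[Z]-F_1$ whose column has degree at least $\theta k$ in $B[Z]-F_1$.
\item $F_3$ consists of the other edges that have both ends in $U$, or have one end in $U$ and $\nabla f>0$.
\item $F_4$ consists of the rest.
\end{itemize}
Let $\delta_i(w)$ be the $F_i$-degree of $w$ divided by $k$. The graph $B[Z]-F_1-F_2$ has maximum degree less than $\theta k$, and $qm\le\theta k$. Hence $\delta_3\le3\theta$. Note also that $\sum_wb(w)^2\le\Phi/q^6$, by Lemma \ref{lem_strands}(a).

Let $\psi(w)$ be the distance from $f(w)$ to the nearest integer, so that $\Var f_w=O(\psi(w))$. We claim that
\begin{equation}\label{eq_psi}
\sum_w(\delta_3(w)+\delta_4(w))\psi(w)=\frac1k\sum_{vu\in F_3\cup F_4}(\psi(v)+\psi(u))=O(q\Phi).
\end{equation}
If an end of $vu$ is outside $U$, then $\psi(v)+\psi(u)\le|\nabla f(vu)|$. Otherwise some end $w$ has at most $2\theta k$ neighbors in $U$: take an end outside $Z$ if there is one, and the row if not. We have $\psi(v)+\psi(u)\le2\psi(w)+|\nabla f(vu)|$. If $w$ is normal, it has at least $k/2$ neighbors outside $U$, so $\psi(w)\le\frac2k\sum_{e\ni w}|\nabla f(e)|$. Summing gives the bound $O(\mu+n/k^3)$, which proves (\ref{eq_psi}).

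By (\ref{eq_sigma}), $K=\sum_i\nabla_{F_i}z+\Sigma(bz)$. We bound these terms in three groups.

\medskip\noindent\textit{The sets $F_1$ and $F_2$.}
These are empty unless $T\neq\emptyset$. So we may assume that $\Phi=\Omega(q^{11})$, and then $T$ has complexity $\tO(\Phi/q^{11})$. Apply Lemma \ref{lem_container} to $F_i$ with $d=\theta k$ and $\gamma=q^7$, taking $Q$ to be the columns of $F_1$ or the rows of $F_2$. We get an envelope $f^i$ with
\[\nabla_{F_i}f^i\le q^7|Z|/k=O(\Phi/q).\]
The set $T$ and the fractional parts of $f^i$ together have complexity $s_i=\tO(\Phi/q^5+\|f^i\|_{F_i}/q^4)$.

We first show that $f^i$ is near $f$. Let $x(w)$ be the positive part of $f^i-f$ on rows, and of $f-f^i$ on columns. At a terminal, $x(w)\le\omega(w)+|z(w)-f^\ell(w)|$. At other nodes, let $\phi_w=|f^i_w-f_w|$ if $x(w)>0$, and $\phi_w=0$ otherwise. Then
\[\phi_w(\ell(w))\le|z(w)-f^\ell(w)|,\qquad\bar\phi_w\ge x(w)-O(1/m),\qquad\Var\phi_w=O(\bar\phi_w).\]
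This family has complexity $s'=O(s+s_i)$, since $O(|T_0|+|T|)$ bits describe $h$ on $T_0\cup T$ up to one common shift. By Lemma \ref{lem_labels} with $\chi=0$, the sum $\xi=\sum_w\bar\phi_w$ satisfies $\xi\le\sigma+\tO(\sqrt{s'(\xi+s')})$. It follows that $\sum_wx(w)=\tO(q\Phi+s_i)$. Hence
\[\Delta_i:=\sum_w\delta_i(w)|f^i(w)-f(w)|=\nabla_{F_i}f^i-\nabla_{F_i}f+2\sum_w\delta_i(w)x(w)=\tO(q\Phi+s_i).\]
As $\|f^i\|_{F_i}\le\mu+\Delta_i$, we conclude that $\Delta_i=\tO(q\Phi)$ and $s_i=\tO(\Phi/q^3)$.

Now apply Lemma \ref{lem_labels} to $\phi_w=\delta_1(w)f^1_w+\delta_2(w)f^2_w$, which has complexity $\tO(\Phi/q^3)$. Take the roundings of $f$ as $\chi$. Since $b+\sum_{i=1}^4\delta_i=1$,
\[\phi_w-f_w=\sum_{i=1}^2\delta_i(w)(f^i_w-f_w)-\big(\delta_3(w)+\delta_4(w)+b(w)\big)f_w.\]
We have $\Var(f^i_w-f_w)=O(|f^i(w)-f(w)|)$. So (\ref{eq_psi}) and the bound on $\Delta_i$ give $\sum_w\Var(\phi_w-f_w)=\tO(q\Phi)$, and with (\ref{eq_var}) we get $\mathcal V=\tO(q\Phi)$. By (R1)--(R3),
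\[\nabla_{F_1}z+\nabla_{F_2}z\le\nabla_{F_1}f^1+\nabla_{F_2}f^2+O(|Z|/m)+\tO\Big(\sqrt{\Phi q^{-3}\cdot q\Phi}\Big)=\tO(\Phi/q).\]

\medskip\noindent\textit{The set $F_3$ and the term $\Sigma(bz)$.}
Here the description is long, but the coefficients are small. Apply Lemma \ref{lem_labels} with $\chi=0$, and with $\phi_w=(\delta_3(w)+b(w))f_w/(4\theta)$ at normal nodes and $\phi_w=0$ elsewhere. This family has oscillation at most $1$ and complexity $\tO(\Phi)$, and $\mathcal V=O(q\Phi/\theta)$ by (\ref{eq_psi}). So by (R1)--(R3),
\[\nabla_{F_3}z+\Sigma(bz)\le\nabla_{F_3}f+\Sigma(bf)+O\left(\frac{|U|}m+\frac n{k^3}\right)+\tO\big(\Phi\sqrt{\theta q}\big).\]
Every edge of $F_3$ meets $U$, so $\nabla_{F_3}f\le q|U|/k$. With Lemma \ref{lem_strands}(c), the right side is $\tO(\Phi/q)$.

\medskip\noindent\textit{The set $F_4$.}
Every edge $vu\in F_4$ has an end where $f$ is an integer. If $\nabla f(vu)\le0$, it follows that $z(u)\le\lceil f(u)\rceil\le\lfloor f(v)\rfloor\le z(v)$. Let $F'$ be the set of the other edges of $F_4$. They have both ends outside $U$ and $\nabla f\ge1$, so $F'$ has maximum degree at most $q$. Choose, by a fixed rule, a matching of $\nu\ge|F'|/(2q)$ edges in $F'$. It has complexity $\tO(\Phi)$.

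Condition on the pairs formed in the first round of {\sc RandLabels}. An edge with a terminal end is always free. For any other edge, with probability at least $1/4$ its row gets the lower half and its column the upper half, which makes it free. Each coin affects at most four edges of a matching. By Freedman's inequality and a union bound, it is likely that at least $\nu/8-\tO(\Phi)$ edges of our matching are free. On each of them $\nabla z\le0<\nabla f^\ell$, so each contributes at least $1$ to $\sigma$. Thus $\nu=O(q\Phi)$. As $\nabla z\le1$ on $B$, we get $\nabla_{F_4}z\le|F'|/k=O(q^2\Phi/k)$.

\medskip
Adding the three bounds gives $K=\tO(\Phi/q)$. Labels increase along free arcs. So a cycle of $\pi$ with no kept strand either contains an arc of positive cost, or is one of the fixed points counted in Lemma \ref{lem_strands}(b).
\end{proof}

\section{Analysis of {\sc MergeCycles}}\label{sec_merge}

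The arguments of this section hold for any permutation $\pi$ that contains the kept strands. We divide the graph into a part where strands meet many $4$-cycles, which is handled by step 1, and a nearly closed sparse part, which is handled by the trials. Put $\beta=R^{-8}$, $\zeta=R^{-26}$ and $r=\zeta^4t$.

For an arc $e=(v,u)$ let $\rho(e)=kP^3(v,u)\le1$. Then $e$ has exactly $\rho(e)k^2$ partners among the arcs of $G$, and $\kappa(u)$ is the average of $\rho$ over the arcs entering $u$. Call $e$ \textit{dense} if $\rho(e)\ge\zeta$. This does not depend on the direction of $e$.

\begin{lemma}\label{lem_sparse}
There is a set $S\subseteq V$, depending only on $G$, such that at most $\zeta nk$ edges leave $S$, and $\sum_{v\in S}\kappa(v)\le2\zeta n$. Moreover, a walk of $t/2$ steps from any $v\notin S$ has fewer than $r$ dense arcs with probability at most $2\zeta$.
\end{lemma}

\begin{proof}
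Let $p(v)$ be the probability in the last sentence. In a stationary walk, call a step special if it is dense and fewer than $r$ of the next $t/2$ steps are dense. At most $r$ of any $t/2$ consecutive steps are special, so a given step is special with probability at most $2\zeta^4$. Now $Pp(v)-p(v)$ is at most the probability that the first step from $v$ is special. Since $Pp$ and $p$ have the same sum and $0\le p\le1$,
\[\frac1k\sum_{\{v,u\}\in E}(p(v)-p(u))^2=p^T(p-Pp)\le\sum_v\max(Pp(v)-p(v),0)\le2\zeta^4n.\]
By Cauchy--Schwarz, $\sum_{\{v,u\}\in E}|p(v)-p(u)|\le\zeta^2nk$. So for some $\lambda\in[\zeta,2\zeta]$, at most $\zeta nk$ edges leave $S=\{v:p(v)\ge\lambda\}$. A dense step into $S$ is special with probability at least $\zeta$. Hence at most $2\zeta^3nk$ dense arcs have their head in $S$, and $\sum_{v\in S}\kappa(v)\le\zeta n+2\zeta^3n$.
\end{proof}

Step 1 only merges cycles, so at its end all vertices of a kept strand are still on one cycle.

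\begin{lemma}\label{lem_dense}
It is likely that, after step 1, the strands on light cycles have only $O(Nt/R)$ arcs with an end outside $S$.
\end{lemma}

\begin{proof}
Call a strand \textit{rich} if it has at least $r$ dense arcs. From any position, a strand continues for at least $t/2$ steps in one of the two directions. By reversibility and Lemma \ref{lem_sparse}, the strands that are not rich have $O(\zeta Nt)$ arcs with an end outside $S$, in expectation. It remains to show that $O(N/R)$ rich strands lie on light cycles.

Condition on one strand, and fix a dense arc $e$ on it, with $\rho=\rho(e)$. Let $X$ count the partners of $e$ on another strand, so that $\E X=\rho tk/n$. Given any step of that strand, a step at least two places later has any prescribed tail with probability at most $1/k$. It is thus a partner of $e$ with probability at most $\rho$. So $\E X^2\le(3+\rho t)\E X$. Put $\tau=\zeta t/(2q)$. By Cauchy--Schwarz,
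\[\E\min(X,\tau)\ge\E\frac{\tau X}{\tau+X}\ge\frac{\tau(\E X)^2}{\E[X(\tau+X)]}\ge\frac{\tau\E X}{\tau+3+\rho t}\ge\Big(1-\frac1q\Big)\frac{\tau k}n.\]
By the Chernoff bound, the sum of $\min(X,\tau)$ over the other $N-1$ strands is at least $(1-3/q)\tau D$, except with probability $O(e^{-q})$. It is therefore likely that this holds for all but at most $N$ dense strand arcs.

Suppose that it holds for $e$, and that $e$ is intact and on a light cycle after step 1. This cycle contains fewer than $(1-4/q)D$ strands, so $e$ has at least $\tau D/q$ partners on the remaining strands. Since step 1 has stopped, each of these partners has been removed from $\pi$ or is on a strand that was not kept. By Lemma \ref{lem_strands}(b) there are at most $3N$ such arcs. Each is a partner of at most $4Dt$ kept arcs, because kept strands have no crowded neighbor. So the number of possible arcs $e$ is at most $12NDt\cdot q/(\tau D)=24Nq^2/\zeta$.

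Adding the exceptional and the removed arcs, the strands on light cycles have $O(Nq^2/\zeta)$ dense arcs. Hence only $O(Nq^2/(\zeta r))=O(Nq^2/R^2)$ of them are rich.
\end{proof}

Call a kept arc \textit{good} if both its ends are open and in $S$, and the following hold among the arcs of all $N$ strands: it has between $(1-\beta)Dt$ and $(1+\beta)Dt$ successors, at most $\beta t$ of which are on any one strand, and it has at most $(1+\beta)Dt$ predecessors.

\begin{lemma}\label{lem_good}
It is likely that at most $\beta Nt$ strand arcs have an end in $S$ and are not good, and that there are at most $2\beta NDt^2$ pairs consisting of a good arc and a successor on a strand whose head is outside $S$.
\end{lemma}

\begin{proof}
By the spectral theorem, $kP^j(v,v)\le\kappa(v)$ for $j\ge4$, and $k/n\le\kappa(v)$. Fix a position on a strand, and condition on its vertex $v$. This strand visits $\Gamma(v)$ at most $4+t\kappa(v)$ times in expectation. For another strand, let $X$ count its heads in $\Gamma(v)$. Then $\E X=tk/n$. Two positions that are $j\ge2$ steps apart are both in $\Gamma(v)$ with probability $k^2P^{j+2}(v,v)/n\le\kappa(v)k/n$. So $\E X^2\le(3+t\kappa(v))\E X$, and the same holds for tails.

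By the inequalities of Markov and Chebyshev, the required counts fail at $v$ with probability $O(D(\kappa(v)+1/t)/\beta^2)$. The test for being open fails with probability at most $q^2\kappa(v)$. Averaging over $v\in S$, the expected number of arcs inside $S$ that fail for these reasons is $O(D\zeta Nt/\beta^2)=o(\beta Nt)$. The expected number of strand arcs with exactly one end in $S$ is at most $2\zeta Nt$. With Lemma \ref{lem_strands}(b), this proves the first claim.

In the second claim, at most $Nt\cdot\beta t$ pairs lie on one strand. The expected number of pairs on different strands is at most $(Nt)^2\zeta nk/n^2=\zeta NDt^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_merge}}]
A successful trial cuts some cycles into segments and reconnects them. If a cycle is cut more than once, each of its segments has at least $Dt$ marks. So a new light cycle consists only of whole cycles that were cut once. If it contains the cycle of $e_i$, it also contains that of $e_{i+1}$, with indices modulo $L$. Thus a trial creates at most one light cycle, and all trials together create at most $N/R$. It remains to count the fresh cycles.

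Assume the conclusions of Lemmas \ref{lem_dense} and \ref{lem_good}. Before any given trial, let $A$ be the set of intact good arcs, and let $A^*$ consist of those on fresh cycles. We claim that if $|A^*|\ge Nt/R$, then the trial succeeds with probability at least $1/(4R)$.

Let $M$ be the matrix indexed by $A$ whose entry $M(e,e')$ is $1/((1+\beta)Dt)$ if $e'$ is a successor of $e$, and $0$ otherwise. Its row and column sums are at most $1$. At most $2N+LN/R\le LN$ kept arcs have been removed. So $O(\beta Nt)$ strand arcs outside $A$ have their head in $S$, and each is a successor of at most $4Dt$ kept arcs. With the second claim of Lemma \ref{lem_good}, this gives
\[\eta:=|A|-\mathbf 1^TM\mathbf 1=O(\beta Nt).\]

Give a sequence $e_1,\ldots,e_L$ in $A$ the weight $\prod_{i<L}M(e_i,e_{i+1})$. The trial chooses it with probability at least its weight divided by $Nt$. The sequences with a prescribed $e_i$ have total weight at most $1$. All sequences together have weight at least $|A|-L\eta$, since $\mathbf 1^TM^j(\mathbf 1-M\mathbf 1)\le\eta$ for every $j$. So for each $i$, those with $e_i\in A^*$ have weight at least $|A^*|-L\eta\ge(1-o(1))Nt/R$.

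Summing over $i$, the weighted number of visits to $A^*$ is at least $(4-o(1))RNt$. Sequences with fewer than $R$ visits contribute at most $RNt$, and no sequence has more than $L$ visits. Hence the sequences with at least $R$ visits have weight at least $Nt/(2R)$.

We must exclude sequences with two close arcs. Let $\nu(e)$ be the number of strands containing an arc close to $e$. Consecutive marks on a cycle belong to the same strand, unless the first is the tail of a removed arc or of the last arc of a strand. There are $O(LN)$ such marks, and each is within $Dt$ places of $O(Dt)$ others. So $\sum_{e\in A}\nu(e)=O(LNDt)$. A good arc has at most $\beta t$ successors on one strand. Therefore, for $i<j$, the sequences with $e_j$ close to $e_i$ have weight at most $\sum_e\nu(e)\beta/D$. The sum over all $i<j$ is $O(L^3\beta Nt)=O(Nt/R^2)$. This proves the claim.

The set $A^*$ only shrinks, and at most $N/R$ trials succeed. If $p$ is the probability that $|A^*|\ge Nt/R$ at the end, then the expected number of successes is at least $qNp/(4R)$, so $p\le4/q$. Otherwise, by Lemmas \ref{lem_dense} and \ref{lem_good}, the strands on fresh cycles have $O(Nt/R)$ arcs in total. Each fresh cycle contains a whole strand, so there are $O(N/R)=O(\Phi/q)$ fresh cycles.
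\end{proof}

\section{A $\left(1+O\left(\frac{\log^2k}{k}\right)\right)$-approximation in Time $O(nk\log k)$}\label{sec_fast}

The algorithm of \cite{CV} directs each edge both ways, and passes to a regular spanning subgraph whose degree $d>k/2$ is a power of two. It then samples an ordered partition of the arcs into $d$ cycle covers, and joins the cycles of the best cover by doubled edges. Combining a lemma of that paper with the entropy bound of \cite{C1} gives a much better guarantee for it.

\begin{theorem}
With probability at least $1-2^{-n}$, the $O(nk\log k)$ time algorithm of \cite{CV} returns a tour of length $\left(1+O\left(\frac{\log^2k}k\right)\right)n$.
\end{theorem}

\begin{proof}
By \cite[Lemma 2]{CV}, each ordered partition is sampled with probability at most $(d^d/d!^2)^n$. By \cite[Section 3]{C1}, a random cycle cover of a $j$-regular directed graph whose entropy is $x$ bits has at most
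\[\frac nj\big(\log_2j!+O(\log2j)\big)-x\]
cycles in expectation.

Let $p$ be the probability that the $d$ covers have more than $Cn\log^2(2d)$ cycles in total. Assume that $p>0$, and condition on this event. The partition then has entropy at least $n\log_2(d!^2/d^d)+\log_2p\ge n\log_2(d!/e^d)+\log_2p$. Reveal the covers in order. Given its predecessors, each is a random cycle cover of a regular directed graph, of degree $d,d-1,\ldots,1$ respectively. By the chain rule and $j!\le ej(j/e)^j$,
\[Cn\log^2(2d)\le\sum_{j=1}^d\frac nj\big(\log_2j!+O(\log2j)\big)-n\log_2\frac{d!}{e^d}-\log_2p\le O(n\log^2(2d))-\log_2p.\]
For a large constant $C$ this gives $p\le2^{-n}$. Outside the event, the best cover has $O(n\log^2k/k)$ cycles, and each adds at most $2$ to the length of the tour.
\end{proof}

\section{Concluding Remarks}

Theorem \ref{thm_main} determines the leading constant in the worst-case excess of a tour over $n$, but not the lower order term, and our $\varepsilon$ is very small. It is natural to ask whether $n+2n/(k+1)$ is always an upper bound. For odd $k$, a chain of near-cliques joined by bridges comes within an additive constant of this value. We have not proved this exact bound, nor the exact form of the Magnant--Martin conjecture.

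Our bound is tight only as a comparison with $n$, and a better approximation ratio may be possible against a stronger lower bound on the optimum. It would also be interesting to derandomize the algorithm, and to replace its flow computation by a procedure that runs in $O(nk\log k)$ time.

\end{document}
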